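# The Becker–Döring equations select the Lifshitz–Slyozov profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the mass-conserving Becker–Döring equations with the classical coarsening rates. We prove that every supercritical solution with rapidly decaying initial data is asymptotically self-similar. The limit is the profile predicted by Lifshitz and Slyozov, and the $t^{1/3}$ law holds with their constant. There is no smallness or well-preparedness assumption. The proof combines a tail estimate for time-inhomogeneous birth–death chains with a Liouville theorem for the Lifshitz–Slyozov–Wagner equation.

## 1. Introduction

The Becker–Döring equations for the concentrations $c_l(t)$ of clusters of $l$ particles are

$$\dot c_l=J_{l-1}-J_l\quad(l\ge2),\qquad \dot c_1=-J_1-\sum_{l\ge1}J_l,\qquad J_l=a_lc_1c_l-b_{l+1}c_{l+1}.$$

We take

$$a_l=l^\alpha,\qquad b_l=z_sl^\alpha+q,\qquad 0<\alpha<1,\quad z_s,q>0 .$$

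The classical case, diffusion-limited Ostwald ripening in three dimensions, is $\alpha=1/3$.

The mass $\rho=\sum lc_l$ is conserved. Put $Q_l=\prod_{j<l}a_j/b_{j+1}$ and $\rho_s=\sum lQ_lz_s^l<\infty$. If $\rho>\rho_s$, then $c_l(t)\to Q_lz_s^l$ for each $l$ [BCP, BC], so the excess mass $\rho-\rho_s$ escapes to large sizes.

Formally, the large clusters follow the Lifshitz–Slyozov–Wagner (LSW) equation [P]. That equation has a one-parameter family of self-similar solutions. Lifshitz and Slyozov [LS] and Wagner [W] predicted that only one of them is observed. We prove this selection principle for the Becker–Döring equations.

Define

$$L(t)=\frac{\alpha q}{1-\alpha}\,t,\qquad \Phi(\xi)=\exp\Big(-\int_0^\xi\frac{\alpha\,d\zeta}{1-\alpha+\alpha\zeta-\zeta^\alpha}\Big)\quad(0\le\xi<1),$$

and $\Phi(\xi)=0$ for $\xi\ge1$.

**Theorem 1.** *Let $c_l(0)\ge0$, let $\rho>\rho_s$, and assume*

$$\sum_l \frac{c_l(0)}{Q_lz_s^l}<\infty. \tag{1.1}$$

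*Put $\mathcal C=(\rho-\rho_s)/\int_0^1\Phi$. Then, as $t\to\infty$:*

1. *$c_1(t)-z_s\sim \dfrac{q}{1-\alpha}L(t)^{-\alpha}$;*
2. *$L(t)\sum_{l\ge\xi L(t)}c_l(t)\to\mathcal C\,\Phi(\xi)$ for every $\xi>0$;*
3. *$L(t)^2c_{\lceil\xi L(t)\rceil}(t)\to-\mathcal C\,\Phi'(\xi)$ for every $\xi\in(0,1)$.*

Since $-\log(Q_lz_s^l)$ has order $l^{1-\alpha}$, condition (1.1) holds for all data with an exponential moment, including pure monomer data. For $\alpha=1/3$, the critical size $(q/(c_1-z_s))^3$ is asymptotic to $4qt/27$, and

$$\Phi(r^3)=(1-r)^{-5/3}(1+r/2)^{-4/3}e^{-r/(1-r)} .$$

This is the tail function of the Lifshitz–Slyozov distribution of radii.

The theorem gives no rate of convergence. It does not cover the rates $b_l=a_l(z_s+ql^{-\gamma})$ with $\gamma\neq\alpha$.

### Previous results

Deschamps, Hingant and Yvinec [DHY] derive a Lifshitz–Slyozov equation, with its boundary condition, from a rescaled stochastic Becker–Döring model on finite time intervals. Our subject is the other connection between the two models that they describe: the large-time behaviour of one fixed solution.

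* Penrose [P] and Velázquez [V] treated this problem by formal asymptotics. Meerson [M] argued that fluctuations cause the selection.
* Niethammer [N] and Schlichting [S] proved that rescaled solutions with small free energy and tight initial mass distributions converge along subsequences to LSW solutions. These results do not identify the limit or give a coarsening law.
* For the LSW equation itself, selection fails [NP]. For suitable data, local stability of $\Phi$ is known [NV]. The global results for this profile are coarsening bounds [C] and convergence of the time average of the mean field [CN].
* Selection was proved for a diffusive version of the Carr–Penrose model, which has affine drift and no nucleation [CDW, CD2].

Self-similarity for the Becker–Döring equations is recorded as open in [CD2, PN]. To my knowledge, even the order of the coarsening rate had not been proved.

### A Liouville theorem

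We describe an LSW solution by $w(t,x)$, the number of clusters larger than $x$. It is constant along the characteristics

$$\dot x=\theta(t)x^\alpha-q, \tag{1.2}$$

which end when they reach $0$. Put $\tau(t)=-\log w(t,0)$. If $w(t,\cdot)$ is continuous, integrable, nonincreasing and log-concave, then for $\sigma>\tau(t)$ the equation $w(t,x)=e^{-\sigma}$ has a unique solution $x(t,\sigma)$. This function is concave in $\sigma$, and $x_\sigma$ denotes its right derivative.

**Theorem 2.** *Let $\theta$ be measurable with $0\le\theta(t)\le Ct^{-\alpha}$ on $(0,\infty)$. Let $w\ge0$ be continuous on $(0,\infty)\times[0,\infty)$, nonincreasing and log-concave in $x$, and constant along (1.2). Assume:*

*(a) $\int_0^\infty w\,dx=m$ is constant, $w(t,0)\asymp 1/t$, and $w(t,\cdot)$ is $Ct^{-2}$-Lipschitz;*

*(b) for all real $\sigma_1,\sigma_2$, we have $x_\sigma(t,\sigma_1)/x_\sigma(t,\sigma_2)\to1$ as $t\downarrow0$.*

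*Then $w(t,x)=\dfrac{m}{L(t)\int_0^1\Phi}\,\Phi(x/L(t))$.*

Condition (b) says that the far tail is locally exponential.

Sections 3–5 reduce the Becker–Döring solution to the law of a single cluster. Section 6 shows that fluctuations force (b). Section 7 establishes (a) and deduces Theorem 1. Section 8 proves Theorem 2 and is independent of the other sections.

Several tools come from earlier work. The dissipation estimate is in the spirit of [N]. Log-concavity was used to control coarsening in [C, CDW]. Normalisation by the end of the support comes from [NP]. The exponential of the time-integrated mean field is used as an unknown in [CN, CD1].

## 2. Preliminaries

Replacing $(c,t,q)$ by $(c/z_s,z_st,q/z_s)$, we assume $z_s=1$. Write $u=c_1-1$. Then

$$a_lQ_l=\prod_{j=2}^l(1+q/a_j)^{-1},\qquad \log Q_l\sim-\frac{q}{1-\alpha}l^{1-\alpha}.$$

Constants, including those in $\lesssim$ and $\asymp$, may depend on the solution. A quantity is *negligible* if it is $O(t^{-n})$ for every $n$.

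We use the following results of [BCP, BC]; see also [HY, §2]. The solution exists globally, is unique, conserves mass, and has finite second moment $m_2=\sum l^2c_l$. It satisfies $u(t)\to0$. The free energy and its dissipation,

$$F=\sum_l\Big(c_l\log\frac{c_l}{Q_l}-c_l+Q_l\Big),\qquad D=\sum_lJ_l\log\frac{a_lc_1c_l}{b_{l+1}c_{l+1}},$$

satisfy $F(t)+\int_s^tD=F(s)$.

A *cluster* is the birth–death chain on $\{2,3,\dots\}$ with birth rates $c_1(t)a_l$ and death rates $b_l$, killed when it jumps from $2$ to $1$. It does not explode. Let $\mathcal L_t$ be its generator and $P_{s,t}$ its sub-Markov kernel. Duhamel's formula gives, for $l\ge2$,

$$c_l(t)=\sum_{j\ge2}c_j(s)P_{s,t}(j,l)+\int_s^tc_1(r)^2P_{r,t}(2,l)\,dr. \tag{2.1}$$

We use two standard facts about birth–death chains, both valid for time-dependent rates.

* Two copies can be coupled so that their order is preserved.
* If $\nu'_l/\nu_l$ is monotone in $l$, in the sense of cross products, then $(\nu'P_{s,t})_l/(\nu P_{s,t})_l$ is monotone in the same direction. This follows from the Karlin–McGregor formula [KM].

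Ignoring the killing, the generator multiplies $e^{\eta l}$ by $\mathcal H(l,\eta)$, where

$$\mathcal H(x,\eta)=x^\alpha\mathcal A(\eta)-q(1-e^{-\eta}),\qquad \mathcal A(\eta)=u(e^\eta-1)+2(\cosh\eta-1).$$

The function $\mathcal H$ is convex in $\eta$ and vanishes at $\eta=0$.

## 3. An algebraic decay estimate

**Lemma 3.** *There is $\delta\in(0,\alpha]$ such that, for $t\ge1$,*

$$\sum_{l\ge1}|c_l-Q_l|\lesssim t^{-\delta},\qquad m_2^{1-\alpha}\lesssim t^{1-\delta}.$$

*Proof.* By Hölder's inequality, $\dot m_2=2\sum lJ_l\le C+C|u|m_2^\alpha$. Hence

$$m_2^{1-\alpha}\lesssim t^{1-\alpha}+\int_0^t|u|=o(t). \tag{3.1}$$

Hölder's inequality also shows, for any nonnegative sequence $\hat c$, that

$$\sum l\hat c_l\gtrsim1,\quad \sum l^2\hat c_l\lesssim n\quad\Longrightarrow\quad \sum a_l\hat c_l\gtrsim n^{\alpha-1},\quad \sum\hat c_l\gtrsim n^{-1}. \tag{3.2}$$

Since $c_l\le\rho$ and $|\log Q_l|\lesssim l^{1-\alpha}$,

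$$\sum(\sqrt{c_l}-\sqrt{Q_l})^2\le F\lesssim\sum l^{1-\alpha}(\sqrt{c_l}-\sqrt{Q_l})^2. \tag{3.3}$$

We claim that for some $\delta_1>0$, whenever $|u|$ and $D$ are small,

$$F\lesssim D^{\delta_1}+m_2^{1-\alpha}D. \tag{3.4}$$

Put $y_l=\sqrt{a_lc_l}$. Then

$$\epsilon_l:=\sqrt{1+u}\;y_l-\sqrt{1+q/a_{l+1}}\;y_{l+1}\quad\text{satisfies}\quad\sum\epsilon_l^2\le D. \tag{3.5}$$

*Case 1: $|u|^{6/\alpha}\le D$.* Induction in (3.5) gives $|y_l-\sqrt{a_lQ_l}|\lesssim l(|u|+\sqrt D)$. Splitting (3.3) at $l=n$ gives $F\lesssim n^4(u^2+D)+n^{-\alpha}$. The choice $n\asymp(u^2+D)^{-1/5}$ proves (3.4).

*Case 2: $D<|u|^{6/\alpha}$.* Let $e_l=Q_lc_1^l$ if $ua_l\le q$, and $e_l=0$ otherwise. Then $e_l\le Q_l\exp(ql^{1-\alpha})$, which decays faster than any power of $l$. It follows that

$$\sum l^2(\sqrt{e_l}-\sqrt{Q_l})^2\lesssim u^2 .$$

Put $\tilde y_l=y_l-\sqrt{a_le_l}$ and $n=\lceil(2q/|u|)^{1/\alpha}\rceil$. We show that

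$$\sum_{l\ge n}\tilde y_l^2\lesssim D/u^2,\qquad \max_{l\le n}|\tilde y_l|\lesssim n\sqrt D. \tag{3.6}$$

We have $\tilde y_1=0$, and $\tilde y$ satisfies the recursion (3.5) as long as $ua_{l+1}\le q$.

* If $u<0$, this gives $\|\tilde y\|_2\le\sqrt{1+u}\,\|\tilde y\|_2+\sqrt D$, which implies both bounds.
* If $u>0$, then $q/a_{l+1}\le u/2$ for $l\ge n$. Taking $\ell^2$ norms in (3.5) over $l\ge n$ gives the first bound. The second follows from $|\tilde y_{l+1}|\le|\tilde y_l|+|\epsilon_l|$ when $ua_{l+1}\le q$, and from $y_l\le y_{l+1}+|\epsilon_l|$ when $ua_l>q$.

Set $\hat c_l=\tilde y_l^2/a_l=(\sqrt{c_l}-\sqrt{e_l})^2$. By (3.6), both $\sum_{l<n}l\hat c_l$ and $\sum_l\hat c_l$ are $O(|u|^{2/\alpha})$. Thus (3.3) and Hölder's inequality give

$$F\lesssim u^2+\Big(\sum\hat c_l\Big)^\alpha\lesssim u^2 .$$

On the other hand, $(\sum l\hat c_l)^{1/2}\ge\sqrt\rho-\sqrt{\rho_s}-o(1)$. Applying (3.2) to $(\hat c_l)_{l\ge n}$ and using (3.6) gives $D/u^2\gtrsim m_2^{\alpha-1}$. This proves (3.4).

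Some time in $[t,2t]$ has $D\le F(t)/t$. Hence (3.1) and (3.4) give $F(2t)\le Ct^{-\delta_1}+o(1)F(t)$, so $F\lesssim t^{-\delta_1}$. The lemma follows from (3.3) and (3.1). ∎

## 4. Young clusters and the monomer concentration

Let $\beta=\alpha\delta/8$ and $B=t^\beta$, with $t$ large. For $l\ge2$, split $c_l=c_l^y+c_l^o$ into young and old clusters:

$$c^y(t)=\int_{t-B}^tc_1(s)^2P_{s,t}(2,\cdot)\,ds,\qquad c^o(t)=c(t-B)P_{t-B,t}.$$

Write

$$N^o=\sum c_l^o,\qquad A^o=\sum a_lc^o_l,\qquad M^o=\sum lc_l^o,\qquad \Sigma=qN^o+b_2c_2^o .$$

**Lemma 4.** *Consider a cluster of size at most $\sqrt B+1$ at some time in $[t-B,t]$. Outside an event of negligible probability, it dies within time $B$ and never exceeds size $B$. That event also contributes negligibly to its expected size at time $t$.*

*Proof.* Take $\eta=\frac q4B^{-\alpha}$. By Lemma 3, $\mathcal H(l,\eta)\le-q\eta/2$ for $l\le B$ at all relevant times. Let $X_s$ be the size after time $s$. Then $\exp(\eta X_s+q\eta s/2)$, stopped on leaving $[2,B]$, is a supermartingale. So the exceptional event has probability at most $C\exp(-B^{1-\alpha}/C)$. The last claim follows by Cauchy–Schwarz, because the second moment of the size is at most $t^C$. ∎

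**Lemma 5.** *We have*

$$M^o\to\rho-\rho_s,\qquad t^{-C}\lesssim N^o\lesssim B^2t^{-\delta},\qquad t^{\delta-1}\lesssim A^o\le\rho. \tag{4.1}$$

*There is a kernel $0\le\mathcal K\le C$ such that, up to a negligible error,*

$$\dot u(t)=\int_{t-B}^t\mathcal K(t,s)\,(u(s)-u(t))\,ds-A^ou+\Sigma. \tag{4.2}$$

*Proof.* Fix $t$ and put $z=c_1(t)$. Let $e_l=Q_lz^l$ for $2\le l\le\sqrt B$, and $e_l=0$ otherwise. By detailed balance, up to negligible terms at the cutoff,

$$(e\mathcal L_s)_l+c_1(s)^2\mathbf 1_{l=2}=(u(s)-u(t))\,g_l^s,\qquad g^s_l=(b_l/z-a_l)e_l+c_1(s)\mathbf 1_{l=2}.$$

Here $g^s\ge0$ and $\sum_lg_l^s\le C$. By Lemma 4, $eP_{t-B,t}$ has negligible mass. Duhamel's formula therefore gives

$$c^y(t)-e=\int_{t-B}^t(u(s)-u(t))\,g^sP_{s,t}\,ds, \tag{4.3}$$

up to an error that is negligible in the norm $\sum l|\cdot|$.

Lemmas 3 and 4 now give $\sum_{l\ge2}l|c_l^y-Q_l|\lesssim B^2t^{-\delta}$. Together with Lemma 3 and (3.2), this proves (4.1).

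The monomer equation can be written as

$$\dot u=-2z^2+\sum_{l\ge2}\psi_lc_l,\qquad \psi_l=q-ua_l+b_2\mathbf 1_{l=2}.$$

The sum $\sum\psi_le_l$ telescopes to $2z^2$, up to a negligible term. The old clusters contribute $\Sigma-A^ou$. Inserting (4.3) and using Lemma 4 gives (4.2), with $\mathcal K(t,s)=\sum_{l\le B}\psi_l(g^sP_{s,t})_l$. This kernel has the stated bounds because $0\le\psi_l\le C$ for $l\le B$. ∎

**Lemma 6.** *Let $\omega\gtrsim t^{-C}$ be a $C^1$ function with $B^2\sup_{[t-B,t]}|\dot\omega|=o(A^o\omega)$. Then*

$$\liminf\frac{\Sigma}{A^o\omega}\le\liminf\frac u\omega\le\limsup\frac u\omega\le\limsup\frac{\Sigma}{A^o\omega}.$$

*Every negative power of $t$ is an admissible $\omega$.*

*Proof.* The last claim follows from (4.1).

Let $k$ exceed the right-hand side, and choose $n$ with $t^{-n}=o(\omega)$. Put $\bar u=k\omega+C_1t^{-n}$, with $C_1\ge0$. At a first time $t$ at which $u$ reaches $\bar u$, we have $u(s)-u(t)\le\bar u(s)-\bar u(t)$ for $s\le t$. Hence (4.2) gives

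$$\dot u-\dot{\bar u}\le\Sigma-(k-o(1))A^o\omega-(1-o(1))C_1A^ot^{-n}.$$

The right side is negative for $t\ge t_1$, where $t_1$ does not depend on $C_1$. Choose $C_1$ so that $u<\bar u$ on $[1,t_1]$. Then $u<\bar u$ at all later times.

The lower bound is proved in the same way, using $k\omega-C_1t^{-n}$ with $k$ below the left-hand side. ∎

Apply Lemma 6 with $\omega=t^{-n}$ and $n$ large. By (4.1), $u$ is eventually positive. **Fix a large $t_0$ such that $u>0$ on $[t_0,\infty)$.** By (2.1), $c_2(t_0)>0$.

## 5. Reduction to one cluster

An *origin* is a pair $i=(s,j)$ of one of two kinds: $(t_0,j)$ with $j\ge2$, or $(s,2)$ with $s>t_0$. Let $\mu$ be the measure on origins with weights $c_j(t_0)$ and $c_1(s)^2ds$ respectively. Put

$$p^i_l(t)=P_{s,t}(j,l),\qquad W^i_l=\sum_{k\ge l}p^i_k,\qquad N^i=W_2^i,\qquad M^i=\sum lp_l^i,$$

with $W^i_l=N^i$ for all integers $l\le2$. By (2.1),

$$c^o(t)=\int_{\{s\le t-B\}}p^i(t)\,\mu(di). \tag{5.1}$$

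For the *reference origin* $(t_0,2)$ we omit the superscript.

**Lemma 7.** *Each $W^i_l(t)$ is log-concave in $l$.*

*Proof.* By approximation, we may suppress births from some large size $n$ and start from a log-concave tail that is positive on $[2,n]$. Put $r_l=W^i_{l+1}/W^i_l\le 1$. For $2\le l\le n$,

$$\frac d{dt}\log W^i_l=c_1a_{l-1}(1/r_{l-1}-1)-b_l(1-r_l).$$

Suppose the sequence $r$ is nonincreasing and $r_{l-1}=r_l=r$ for some $3\le l<n$. The numbers $d_l=2a_l-a_{l-1}-a_{l+1}$ are positive and decreasing. Using $r_{l-2}\ge r\ge r_{l+1}$ and $c_1\ge1$, we obtain

$$\frac d{dt}\log\frac{W^i_{l-1}W^i_{l+1}}{(W^i_l)^2}\le(1-r)\Big(d_l-\frac{c_1d_{l-1}}r\Big)\le0 .$$

Nagumo's invariance criterion, applied in the coordinates $\log W^i_l$, gives the claim. ∎

**Lemma 8.** *For each origin, $p_l^i/p_l$ is monotone in $l$, and $N^i/N$ tends to a finite limit $\kappa_\infty(i)$. For origins of the first kind, $\kappa_\infty(i)\ge1$. There is $\kappa\in L^1(\mu)$ such that*

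$$N^i\le\kappa(i)N,\qquad M^i\le\kappa(i)M\qquad\text{whenever }s\le t-B.$$

*Proof.* By the Karlin–McGregor property, $p^i_l/p_l$ is nondecreasing in $l$ for origins of the first kind and nonincreasing for those of the second kind. Since

$$\frac d{dt}\log\frac{N^i}N=b_2\Big(\frac{p_2}N-\frac{p^i_2}{N^i}\Big),$$

the ratio $N^i/N$ is respectively nondecreasing and nonincreasing in time. It remains to construct $\kappa$.

*Origins of the first kind.* Define $S_1=0$ and $S_{l+1}-S_l=1/(a_lQ_l)$. Then $S$ is convex, $S_2=1$, and $\mathcal L_tS=u/Q$.

The sequence $T_l=Q_lS_l$ satisfies $T_{l+1}=(a_lT_l+1)/b_{l+1}$. The fixed point $1/(q+a_{l+1}-a_l)$ of this recursion increases with $l$. By induction, $T_l$ is increasing and at most $1/q$.

The Doob transform by $S$ gives

$$\frac{P_{s,t}f(j)}{S_j}=\hat{\mathbb E}_{s,j}\Big[\frac fS(\hat X_t)\exp\int_s^t\frac{u(r)}{T_{\hat X_r}}\,dr\Big],$$

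where $\hat X$ is a nonexplosive birth–death chain without killing. In particular $P_{s,t}S\le e^{C(t-s)}S$. So (1.1) and (2.1) imply $\sum S_jc_j(t_0)<\infty$.

Now take $s=t_0$ and $f_l=1$ or $f_l=l$. The functional in the expectation is nonincreasing in the path. By monotone coupling, $P_{t_0,t}f(j)\le S_jP_{t_0,t}f(2)$. We may therefore take $\kappa(t_0,j)=S_j$.

*Origins of the second kind.* Let $s'=s+s^\beta$ and $\kappa(s,2)=N^{(s,2)}(s')/N(s')$. If $s\le t-B$, then $t\ge s'$. The two monotonicity properties then give $W^{(s,2)}_l(t)\le\kappa(s,2)W_l(t)$ for all $l$.

To prove integrability, set $I(s)=1+\int_{t_0}^s\kappa(r,2)\,dr$. For large $s$, (4.1) and (5.1) give

$$s^{-C}\lesssim N^o(s')\lesssim I(s)N(s').$$

By Lemma 4, $N^{(s,2)}(s')$ is negligible in $s$. Hence $I'(s)\lesssim s^{-2}I(s)$, and $I$ is bounded. ∎

Lemma 8 and (5.1) give $N\asymp N^o\to0$ and $M\asymp1$. Put $\ell=1/N$. For large $t$ we have

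$$W_l\lesssim Ne^{-l/(C\ell)},\qquad 0\le\dot\ell\le C,\qquad u\asymp\ell^{-\alpha}. \tag{5.2}$$

The first bound follows from Markov's inequality and log-concavity. For the second, log-concavity gives $M-N\le N^2/p_2$, while $\dot\ell=b_2p_2/N^2$.

For the third, Hölder's inequality gives $A^o\lesssim N^{1-\alpha}$. The reverse bound follows from (3.2) applied to $p$. The function $\omega=N^\alpha$ is admissible in Lemma 6, because $|\dot N|\lesssim N^2$ and $B^2N^\alpha\to0$. Since $\Sigma\asymp N$, that lemma gives $u\asymp N^\alpha$.

## 6. Fluctuations make the tail locally exponential

This section uses only that $u$ is bounded and nonnegative, together with Lemma 7.

For $t\ge t_0$, let $\tau=-\log N$ and $\Lambda(t,\eta)=\log\sum_le^{\eta l}p_l(t)$. The birth rates are sublinear, so $\Lambda$ is finite and smooth in $\eta$, and its $\eta$-derivatives are $C^1$ in $t$. Define

$$x=\Lambda_\eta,\qquad V=\Lambda_{\eta\eta},\qquad v=\eta^2V,\qquad\sigma=\eta x-\Lambda .$$

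Thus $x$ and $V$ are the mean and variance of a random variable $X$ with the tilted law $e^{\eta l-\Lambda}p_l$. At fixed $t$ we have $d\sigma=\eta\,dx$ and $\sigma|_{\eta=0}=\tau$. For $\eta\geq0$ we also have $\eta x\ge\sigma-\tau$.

Let $\tilde X$ be $X$ minus an independent geometric variable on $\{0,1,\dots\}$ with ratio $e^{-\eta}$. Its law is

$$\mathbb P(\tilde X=j)=(1-e^{-\eta})e^{\eta j-\Lambda}W_j,\qquad j\in\mathbb Z, \tag{6.1}$$

which is log-concave.

**Proposition 9.** *For every $R\ge1$ there is $G$ such that, for all $T>t_0$ and $\eta_T\in(0,1]$,*

$$\sigma(T,\eta_T)\ge\tau(T)+G\quad\Longrightarrow\quad v(T,\eta_T)>R .$$

*Proof.* Suppose that $\sigma_T:=\sigma(T,\eta_T)\ge\tau(T)+G$ and $v(T,\eta_T)\le R$, where $G$ is large. Solve

$$\dot\eta=-\alpha x^{\alpha-1}\mathcal A(\eta),\qquad\eta(T)=\eta_T,$$

backwards in time, and evaluate all quantities along this curve. Let $[t_1,T]$ be the maximal interval on which

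$$v\le2R,\qquad\eta\le2,\qquad\sigma\ge\sigma_T-G/4. \tag{6.2}$$

Since $\sigma(t_0,\cdot)=0$, we have $t_1>t_0$. We show that all three inequalities are strict at $t_1$, which contradicts maximality.

*Step 1: moments.* The two tails of a log-concave law on $\mathbb Z$ are log-concave. By Chebyshev's inequality, they decay exponentially on the scale $1+\sqrt{\operatorname{Var}}$. Under (6.2), this and Jensen's inequality give

$$\mathbb E|\tilde X-x|^4+\mathbb E|X-x|^4\le C_R\eta^{-4}.$$

Since $x\ge2$, it follows that

$$\chi:=e^{\eta-\tau-\Lambda}=\mathbb P(\tilde X\le1)\le C_R(\eta x)^{-4}.$$

Let $f(\eta)=\mathbb EX^\alpha$. Then $f'=\mathbb E[(X^\alpha-f)(X-x)]$ and $f''=\mathbb E[(X^\alpha-f)(X-x)^2]$. The elementary inequality

$$|X^\alpha-x^\alpha-\alpha x^{\alpha-1}(X-x)|\le x^{\alpha-2}(X-x)^2$$

therefore yields

$$f=x^\alpha+O_R\Big(\frac{x^{\alpha-2}}{\eta^{2}}\Big),\quad f'=\alpha x^{\alpha-1}V+O_R\Big(\frac{x^{\alpha-2}}{\eta^{3}}\Big),\quad f''=\alpha x^{\alpha-1}\Lambda_{\eta\eta\eta}+O_R\Big(\frac{x^{\alpha-2}}{\eta^{4}}\Big).$$

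*Step 2: evolution.* The forward equation reads

$$\partial_t\Lambda=\mathcal Af-q(1-e^{-\eta})-\dot\tau\chi. \tag{6.3}$$

Define three rates, which measure diffusion, nonlinearity of the drift, and killing:

$$\mathcal D=x^\alpha\eta^2,\qquad\mathcal N=\mathcal Ax^{\alpha-2}\eta^{-2},\qquad\mathcal M=\frac{\dot\tau}{(\sigma-\tau)^2}.$$

For $\eta\le2$ we have $\eta\mathcal A'+\eta^2\mathcal A''\lesssim\mathcal A$. Differentiate (6.3) once and twice in $\eta$. The choice of $\dot\eta$ cancels the leading parts of $\mathcal Af'$ and $\mathcal Af''$ respectively, leaving

$$\dot x=\mathcal H_\eta(x,\eta)+O_R(\mathcal N/\eta)+\dot\tau(x-1)\chi,$$

$$\dot V=\mathcal H_{\eta\eta}(x,\eta)+2\alpha x^{\alpha-1}\mathcal A'V+O_R(\mathcal N/\eta^2)-\dot\tau\big((x-1)^2-V\big)\chi .$$

Also $\dot\sigma=\eta\dot x-\partial_t\Lambda$. Convexity gives $\eta\mathcal H_\eta\ge\mathcal H$ and $\eta\mathcal A'\ge\mathcal A$. Moreover $2x^\alpha\le\mathcal H_{\eta\eta}\le Cx^\alpha$. Using the bound on $\chi$ and $\eta x\ge\sigma-\tau$, we conclude that

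$$\eta\dot x\ge\mathcal H(x,\eta)-C_R\mathcal N, \tag{6.4}$$

$$\dot v\ge2\mathcal D-C_R(\mathcal N+\mathcal M),\qquad \dot\sigma\le C\mathcal D+C_R(\mathcal N+\mathcal M). \tag{6.5}$$

Since $\tau$ is nondecreasing and $\sigma\ge\tau(T)+3G/4$, we have $\int_{t_1}^T\mathcal M\le2/G$.

*Step 3: the accumulated nonlinearity is small.* Define $\eta_1(t)\in(0,\eta(t))$ by $\sigma(t,\eta_1)=\sigma_T-G/2$. Put $Y=\Lambda_\eta(t,\eta_1)$ and $Z=\eta(x-Y)$. From $d\sigma=\eta\,dx$ we get $Z\ge G/4$.

Differentiate the relation defining $\eta_1$. By (6.3), Jensen's inequality and convexity in $\eta$,

$$\dot Y=\frac{\partial_t\Lambda(t,\eta_1)}{\eta_1}\le\frac{\mathcal H(Y,\eta_1)}{\eta_1}\le\frac{\mathcal H(Y,\eta)}\eta .$$

Together with (6.4), this gives

$$\dot Z\ge\mathcal A\,\big[x^\alpha-Y^\alpha-\alpha x^{\alpha-1}(x-Y)\big]-C_R\mathcal N\ge\Big(\frac{\alpha(1-\alpha)}2Z^2-C_R\Big)\mathcal N .$$

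For large $G$ it follows that $\mathcal N\le C\dot Z/Z^2$. Hence $\int_{t_1}^T\mathcal N\le C/G$.

*Step 4: conclusion.* For large $G$, integrating (6.5) gives

$$v(t_1)<2R,\qquad\int_{t_1}^T\mathcal D\le R,\qquad\sigma(t_1)\ge\sigma_T-CR-1>\sigma_T-G/4 .$$

Finally, $|\dot\eta|\lesssim\mathcal D/(\eta x)\lesssim\mathcal D/G$, so $\eta(t_1)\le1+CR/G<2$. ∎

Let $\eta_l=\log(W_l/W_{l+1})$. By Lemma 7, it is nondecreasing in $l$.

**Corollary 10.** *For $\epsilon\in(0,1)$ and $K\ge1$, there is $G$ with the following property. If $t>t_0$, $l\le l'$, and*

$$W_l\le e^{-G}N,\qquad W_{l'}\ge e^{-K}W_l,\qquad\eta_{l-1}\le\tfrac12,$$

*then $\eta_{l'}\le(1+\epsilon)\eta_{l-1}$.*

*Proof.* Suppose not, and take $\eta=(1+\epsilon/2)\eta_{l-1}\in(0,1]$. The law (6.1) decays with ratio at most $e^{-\epsilon\eta/3}$ to the left of $l$ and to the right of $l'$. Also $l'-l\le2K/\eta$. Therefore

$$\mathbb E(\tilde X-l)^2\le C_{K,\epsilon}\,\eta^{-2},\qquad e^\Lambda\le C_{K,\epsilon}\,e^{\eta l}W_l .$$

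These bounds give $v\le C_{K,\epsilon}$ and $\sigma\ge\tau+G-C_{K,\epsilon}$. For large $G$ this contradicts Proposition 9. ∎

## 7. Proof of Theorem 1

We use the standard fluid limit for one cluster. Suppose $\ell_n\to\infty$, and the nonnegative functions $\ell_n^\alpha u(t_n+\ell_ns)$ are locally bounded uniformly in $n$ and converge weak-\* to $\theta(s)$. Measure both size and time in units of $\ell_n$. If the initial sizes converge, then the path converges in probability to the characteristic (1.2). Its death time converges to the time at which that characteristic reaches $0$.

Indeed, the martingale part has variance $O(\ell_n^{\alpha-1})$. Gronwall's lemma applies away from $0$, and near $0$ the drift is at most $-q/2$.

### The order of coarsening

**Lemma 11.** *We have $N\asymp1/t$ and $\|p\|_\infty:=\max_lp_l\lesssim t^{-2}$.*

*Proof.* Let $l_*$ maximise $p_l$. We first show that

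$$W_{l_*}\ge\gamma N \tag{7.1}$$

for a constant $\gamma>0$. Suppose $W_{l_*}/N$ is very small, and let $l$ be the largest index with $W_l\ge2W_{l_*}$. Then $W_l\le3W_{l_*}$ and

$$\eta_{l-1}\le\frac{p_{l-1}}{W_l}\le\frac{p_{l_*}}{2W_{l_*}}\le\tfrac12\min(1,\eta_{l_*}).$$

This contradicts Corollary 10 and proves (7.1). Markov's inequality then gives $l_*\lesssim\ell$.

At a maximum, concavity of $a_l$ gives $\dot p_{l_*}\le-u(a_{l_*}-a_{l_*-1})p_{l_*}$. By (5.2), there is $\gamma_1>0$ such that, for almost every large $t$,

$$\frac d{dt}\log\|p\|_\infty\le-\frac{\gamma_1}\ell. \tag{7.2}$$

Put $\Pi=\ell^2\|p\|_\infty$. By (5.2), $\Pi\gtrsim1$. We claim that for each $U>0$, if $t$ and $\Pi(t)$ are large enough, then

$$\ell(t+U\ell(t))\le2\ell(t)/\gamma. \tag{7.3}$$

Take $t_n\to\infty$ with $\Pi(t_n)\to\infty$, and let $\ell_n=\ell(t_n)$. Pass to a subsequence along which the fluid limit holds and $l_*/\ell_n\to x_*$. By log-concavity,

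$$W_l\le N\exp(-(l-l_*)\Pi/\ell)\qquad(l\ge l_*).$$

So, for every $\epsilon>0$, a vanishing fraction of the surviving clusters lies above $(x_*+\epsilon)\ell_n$.

If the characteristic from $x_*$ reached $0$ by time $U$, then $N(t_n+(U+1)\ell_n)/N(t_n)$ would tend to $0$. This is impossible because $\dot\ell\le C$. Hence the characteristic survives. Monotone coupling and (7.1) then give $N(t_n+U\ell_n)\ge(\gamma-o(1))N(t_n)$, which proves (7.3).

When (7.3) holds, (7.2) gives

$$\Pi(t+U\ell(t))\le4\gamma^{-2}e^{-\gamma\gamma_1U/2}\,\Pi(t).$$

Fix $U$ so that this factor is less than $1$. On any interval $[t,t+U\ell(t)]$, $\Pi$ grows by at most the factor $(1+CU)^2$. Iterating over such intervals shows that $\Pi$ is bounded.

Thus $\|p\|_\infty\asymp\ell^{-2}$. By (7.2), $\ell$ doubles within time $C\ell$, so $\ell\gtrsim t$. The reverse bound follows from (5.2). ∎

### Scaling limits

Let $t_n\to\infty$ and put

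$$w_n(s,x)=t_nW_{\lceil t_nx\rceil}(t_ns),\qquad\theta_n(s)=t_n^\alpha u(t_ns).$$

By (5.2) and Lemma 11, we can pass to a subsequence along which $\theta_n$ converges locally weak-\* to some $\theta\asymp s^{-\alpha}$, and $w_n(1/k,\cdot)$ converges uniformly for each positive integer $k$.

The fluid limit then gives $w_n(s,\cdot)\to w(s,\cdot)$ for every $s>0$, uniformly and in $L^1$. The limit is continuous, nonincreasing and log-concave in $x$, and constant along (1.2). It satisfies the two bounds in (a).

It also satisfies (b). Difference quotients of converging convex functions converge at points where the limit is differentiable. Apply this to the piecewise linear interpolations of $-\log w_n$. Corollary 10, with $K=\sigma_2-\sigma_1+2$, yields

$$1\le\frac{x_\sigma(s,\sigma_1)}{x_\sigma(s,\sigma_2)}\le1+\epsilon\qquad\text{if }\sigma_1<\sigma_2\text{ and }\sigma_1+\log w(s,0)>G+1 .$$

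The last condition holds for small $s$.

### Conservation of mass in the limit

Fix an origin $i$ and a point $x>0$ with $w(1,x)>0$. Since $w(s,0)\to0$, the characteristic through $(1,x)$ reaches $0$ at a finite time $s_x$. By Lemma 8,

$$t_nN^i(t_ns_x)\to\kappa_\infty(i)\,w(s_x,0)=\kappa_\infty(i)\,w(1,x).$$

The flow (1.2) does not decrease distances. So, with probability tending to one, a cluster larger than $(x+\epsilon)t_n$ at time $t_n$ is alive at time $t_ns_x$, and one smaller than $(x-\epsilon)t_n$ is dead. By continuity and monotonicity of $w$,

$$t_nW^i_{\lceil t_nx\rceil}(t_n)\to\kappa_\infty(i)\,w(1,x)\qquad\text{for all }x\ge0. \tag{7.4}$$

This convergence also holds in $L^1$. For origins of the second kind, use domination by a multiple of $W$. For those of the first kind, the limit is nonzero and integrable, so log-concavity gives a uniform exponential tail.

The sequence $t_n$ was arbitrary, so $M^i/M\to\kappa_\infty(i)$. Lemma 8 and dominated convergence in (5.1) give

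$$\frac{M^o}M\to\bar\kappa:=\int\kappa_\infty\,d\mu\in(0,\infty).$$

Hence $M\to(\rho-\rho_s)/\bar\kappa$, and every limit $w$ has this constant mass.

### Conclusion

Theorem 2 now identifies every subsequential limit. Thus $LW_{\lceil\xi L\rceil}\to(\mathcal C/\bar\kappa)\Phi(\xi)$. By (7.4) and dominated convergence,

$$L\sum_{l\ge\xi L}c_l^o\to\mathcal C\,\Phi(\xi)\qquad(\xi\ge0). \tag{7.5}$$

Young clusters larger than $B$ are negligible. This proves assertion 2.

Let $0<\xi<1$ and $l=\lceil\xi L\rceil$. Convergence of slopes of convex functions gives $L^2p_l\to-(\mathcal C/\bar\kappa)\Phi'(\xi)$. Since $p^i_l/p_l$ is monotone in $l$, it lies between

$$\frac{N^i-W^i_l}{N-W_l}\qquad\text{and}\qquad\frac{W_l^i}{W_l}.$$

Both ratios tend to $\kappa_\infty(i)$, and both are at most $C_\xi\kappa(i)$ for the origins in (5.1). Dominated convergence proves assertion 3.

Finally, (7.5) and continuity of $\Phi$ at $0$ give $c_2^o=o(N^o)$. Since $M^o$ is bounded, (7.5) also gives

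$$\frac{A^o}{N^oL^\alpha}\to-\int_0^1\xi^\alpha\Phi'(\xi)\,d\xi=1-\alpha .$$

The last equality follows by integrating $-(1-\alpha+\alpha\xi-\xi^\alpha)\Phi'=\alpha\Phi$. Lemma 6 with $\omega=L^{-\alpha}$ proves assertion 1. ∎

## 8. Proof of Theorem 2

The notation of this section is independent of Sections 2–7. Rescale time so that $q=1$, and put $k=\alpha/(1-\alpha)$. Brackets $\langle\cdot\rangle$ denote averages against $-\partial_xw\,dx/w(t,0)$.

The function $\tau$ is nondecreasing and $\tau=\log t+O(1)$. For fixed $\sigma$, the curve $x(\cdot,\sigma)$ is a characteristic on the interval $\{t:\tau(t)<\sigma\}$.

We also have $x(t,\sigma)\to0$ as $\sigma\downarrow\tau(t)$. Otherwise $w(t,\cdot)$ would be constant near $0$. At a sufficiently early time, $w$ would then be constant on an interval, at a positive level below its maximum. Log-concavity rules this out.

Differentiating $m=\int_\tau^\infty xe^{-\sigma}d\sigma$ gives $\theta=1/\langle x^\alpha\rangle$ almost everywhere. We may therefore take $\theta$ continuous.

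### Step 1: coordinates

Markov's inequality and concavity give $x(t,\sigma)\le Ct(\sigma-\tau)$ for $\sigma\ge\tau+1$. Hence $x(t,\sigma)\to0$ as $t\downarrow0$. The variable $y=x^{1-\alpha}$ satisfies

$$\dot y=(1-\alpha)(\theta-y^{-k})\le Ct^{-\alpha}.$$

Together with (a), this gives $Y(t):=\sup_\sigma y(t,\sigma)\asymp t^{1-\alpha}$. The function $Y$ solves the same equation as $y$.

Define a new time $s$ and new variables by

$$ds=(1-\alpha)Y^{-k-1}dt,\qquad z=\frac yY,\qquad r=\frac1{1-z},\qquad \varepsilon=\theta Y^k-1-k .$$

Then $ds\asymp dt/t$, so $s$ ranges over $\mathbb R$. Mass conservation becomes

$$\langle z^k\rangle=\frac1{1+k+\varepsilon}. \tag{8.1}$$

The binomial series gives

$$h(r):=\frac{z^{-k}-1}{1-z}-k=\sum_{n\ge1}h_nr^{-n},\qquad h_n=\binom{k+n}{n+1}>0 .$$

Put $H(r)=rh(r)$. It is convex and decreases to $h_1$. At fixed $\sigma$, a direct computation gives

$$\partial_s\log r=\varepsilon-h(r),\qquad\partial_s\log r_\sigma=\varepsilon+|H'(r)|. \tag{8.2}$$

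### Step 2: consequences of (b)

Fix $\sigma_1<\sigma_2$, and write subscripts $1,2$ for values at these levels. By concavity, $1\le x_2/x_1\le(\sigma_2-\tau)/(\sigma_1-\tau)$, which tends to $1$ as $s\to-\infty$. So (b) also holds for the concave function $y$.

For every $K>0$,

$$\frac{r_2}{r_1}-1=\frac{y_2-y_1}{Y-y_2}\le\frac{(\sigma_2-\sigma_1)\,y_\sigma(\sigma_1)}{K\,y_\sigma(\sigma_2+K)} .$$

Thus $r_2/r_1\to1$. Since $r_\sigma=r^2y_\sigma/Y$, also $r_\sigma(\sigma_1)/r_\sigma(\sigma_2)\to1$. Integrating (8.2), we get

$$\log\frac{r_2}{r_1}=\int_{-\infty}^s\big(h(r_1)-h(r_2)\big),\qquad \log\frac{r_\sigma(\sigma_1)}{r_\sigma(\sigma_2)}=\int_{-\infty}^s\big(|H'(r_1)|-|H'(r_2)|\big). \tag{8.3}$$

In particular, $r$ is concave in $\sigma$.

### Step 3: $r_\sigma\asymp1$ uniformly for $\sigma\ge\tau+1$

The Lipschitz bound in (a) gives $z_\sigma\gtrsim1$ on $(\tau,\tau+2]$. Hence, at $\sigma=\tau+1$, we have $r-1\asymp1$ and, by concavity, $r_\sigma\asymp1$.

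For $a\ge1$, put $d(a)=\sup_s1/r(s,\tau(s)+a)\le1$. When $r$ is bounded away from $1$, the series for $h$ shows that $H''(r)\le C|h'(r)|/r$. Since $\tau$ is nondecreasing, comparing the integrands in (8.3) gives

$$\log\frac{r_\sigma(\sigma_1)}{r_\sigma(\sigma_2)}\le C\,d(a)\log\frac{r_2}{r_1}\qquad(\sigma_2>\sigma_1\ge\tau+a). \tag{8.4}$$

With $a=1$ this gives $r_\sigma\gtrsim r^{-C}$. Integrating, $d(a)\lesssim a^{-b}$ for some $b>0$.

Now apply (8.4) with $\sigma_1=\tau+2^j$ and $\sigma_2=\tau+2^{j+1}$. By concavity, $r_2/r_1\le2$. Since $\sum_jd(2^j)<\infty$, the claim follows.

We can therefore define

$$\lambda(s)=\lim_{\sigma\to\infty}\frac1{r_\sigma(s,\sigma)},\qquad 0<\lambda_-:=\inf\lambda\le\lambda_+:=\sup\lambda<\infty .$$

Letting $\sigma\to\infty$ in (8.2) and $\sigma_2\to\infty$ in (8.3) gives

$$\frac{d}{ds}\log\lambda=-\varepsilon,\qquad\log(\lambda r_\sigma)=\int_{-\infty}^s|H'(r)|. \tag{8.5}$$

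### Step 4: a maximum principle for $\lambda$

Along a characteristic, $R=\lambda r$ satisfies $\partial_s\log R=-h(r)<0$. By Step 3, $R\to\infty$ as $s\to-\infty$. We use $R$ as the integration variable in (8.5):

$$\log(\lambda r_\sigma)=\int_{\lambda r}^\infty\Psi\Big(\frac R{\tilde\lambda(R)}\Big)\frac{dR}R,\qquad \Psi(r)=-\frac{rH'(r)}{H(r)}=\frac{\sum(n-1)h_nr^{-n}}{\sum h_nr^{-n}}.$$

Here $\tilde\lambda(R)\in[\lambda_-,\lambda_+]$ is the value of $\lambda$ at the corresponding earlier time.

The function $\Psi$ is decreasing: its derivative with respect to $\log r$ is minus the variance of $n$ under the weights $h_nr^{-n}$. Moreover $\int_r^\infty\Psi(r')\,dr'/r'=\log(H(r)/h_1)$. Replacing $\tilde\lambda$ by $\lambda_-$ or $\lambda_+$, we obtain

$$H(r\lambda/\lambda_-)\le h_1\lambda\,r_\sigma\le H(r\lambda/\lambda_+), \tag{8.6}$$

with the convention $H=+\infty$ on $(0,1]$.

Define

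$$U(z)=h_1\int_1^{1/(1-z)}\frac{dr}{H(r)},\qquad E(\lambda)=\int_0^1kz^{k-1}e^{-\lambda U(z)}dz .$$

The function $E$ is strictly decreasing. At each time,

$$\sigma-\tau=\int_1^r\frac{dr}{r_\sigma},\qquad\langle z^k\rangle=\int_0^1kz^{k-1}e^{-(\sigma-\tau)}dz .$$

Since $\log\lambda$ is a bounded $C^1$ function on $\mathbb R$, there is a sequence of times along which $\lambda\to\lambda_-$ and $\varepsilon\to0$. Along it, the first inequality in (8.6) gives $\limsup(\sigma-\tau)\le\lambda_-U(z)$ for each $z\in(0,1)$. By (8.1),

$$\frac1{1+k}\ge E(\lambda_-).$$

There is likewise a sequence along which $\lambda\to\lambda_+$ and $\varepsilon\to0$. The second inequality in (8.6) gives $\liminf(\sigma-\tau)\ge\lambda_+U(z)$, so

$$\frac1{1+k}\le E(\lambda_+).$$

Since $E$ is strictly decreasing, $\lambda_+=\lambda_-$. Hence $\varepsilon\equiv0$, and (8.6) gives $\sigma-\tau=\lambda U(z)$.

### Step 5: identification

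The endpoint $X=Y^{1+k}$ of the support satisfies $\dot X=\theta Y^k-1=k$ and $X(0+)=0$. Thus $X=kt=L(t)$.

By Step 4, $w(t,x)=w(t,0)\,\phi(x/L(t))$ for a fixed profile $\phi$ that is smooth on $(0,1)$ and has $\phi(0)=1$. Mass conservation gives $w(t,0)=m/(L(t)\int\phi)$. Since $\theta=(1+k)L^{-\alpha}$, constancy along (1.2) reduces to

$$-(1-\alpha+\alpha\xi-\xi^\alpha)\,\phi'(\xi)=\alpha\,\phi(\xi).$$

Therefore $\phi=\Phi$. ∎
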